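\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin={3cm,3cm},centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{examples*}{Examples}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\CS}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\rd}[1]{\lfloor #1\rceil}

\begin{document}

\title[Pointwise convergence of integer part polynomial averages]{Pointwise convergence of integer part independent polynomial averages}
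\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Karageorgos and Koutsogiannis proved that multiple ergodic averages along the integer parts of strongly independent real polynomials converge in the mean to the expected limit. We prove that they converge almost everywhere, along the integers and along the primes, under a weak Diophantine condition. This condition holds for every strongly independent family with algebraic coefficients, and for almost every family. The system is arbitrary, and the polynomials may have equal degrees and equal leading terms.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an invertible measure preserving transformation of a probability space $(X,\mathcal B,\mu)$. We call $(X,\mathcal B,\mu,T)$ a \emph{system}. The averages
\begin{equation}\label{E:avg}
\frac1N\sum_{n=1}^N f_1(T^{a_1(n)}x)\cdots f_\ell(T^{a_\ell(n)}x)
\end{equation}
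have been studied since Furstenberg's proof of Szemer\'edi's theorem \cite{Fu}. For integer polynomials $a_i$ they converge in the mean (see \cite{Wa} and the references there), but the limit depends on the fine structure of the system. Karageorgos and Koutsogiannis \cite{KK} found a class of polynomial iterates for which it does not. If $a_i=\fl{p_i}$ and the real polynomials $p_i$ are \emph{strongly independent}, then in every ergodic system \eqref{E:avg} converges in $L^2(\mu)$ to $\prod_i\int f_i\,d\mu$. This mean theory has since been extended to commuting transformations and Hardy sequences \cite{FK,DKKST1,DKKST2}.

Much less is known about almost everywhere convergence, which for integer polynomials is part of the Furstenberg--Bergelson--Leibman conjecture. Bourgain treated one real polynomial \cite{Bo1} and two linear integer iterates \cite{Bo2}. Krause, Mirek and Tao \cite{KMT} treated the pair $n,P(n)$. The closest result to ours is due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. It covers commuting transformations and any number of integer polynomials of \emph{distinct degrees}; see \cite{KMTT,MWW} for versions along primes. For mixing systems, the iterates $n,2n,\dots,\ell n$ are treated in the recent preprint \cite{OA}. We know of no pointwise theorem for general systems that allows two different nonlinear polynomial iterates of the same degree.

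In this paper we upgrade the main theorem of \cite{KK}, and its version along primes, to almost everywhere convergence (Theorems~\ref{T:main} and~\ref{T:primes}). We need a weak Diophantine condition, but no restriction on the degrees or leading terms.

As in \cite{CDKR}, it suffices to obtain summable decay when one function is a coboundary. We deduce this from an inverse theorem, Theorem~\ref{T:inv}. Equal degrees cause two difficulties. First, the polynomials approximate a linear pattern, so higher order obstructions survive the degree lowering method of Peluse and Prendiville \cite{Pe,PP}. Second, equal leading terms give Gowers norm control only on short intervals (see \cite[Example~1.2]{KKL}).

We use degree lowering only to reduce to modulated, slowly varying functions. For these we may perturb the iterates so that they take equal values at two points near the origin. We call such polynomials \emph{pinched}. We show that the functions can be replaced, one at a time, by pinched nilsequences, and that pinching forces the modulations to be nearly rational. The main tools are the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, Leng's equidistribution theorem \cite{Le}, and the concatenation theorem of Kravitz, Kuca and Leng \cite{KKL}. Replacing a function by a dual function is the ``stashing'' device of \cite{Ma}. Lowering the step of a nilsequence by a matching one is modelled on \cite{GTZ,LSS}. Efficient equidistribution was used to compare polynomial averages in \cite{AS}.

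\subsection*{Notation}
We write $[N]=\{1,\dots,N\}$, $[\pm N]=\{-N,\dots,N\}$, $e(t)=e^{2\pi it}$ and $Tf=f\circ T$. The integer part of $t$ is $\fl t$, a nearest integer is $\rd t$, and $\|t\|=|t-\rd t|$. The symbol $\E$ denotes an average and $\CC$ complex conjugation. We put $\Delta_hf(y)=f(y+h)\overline{f(y)}$ and $\Delta_{(h_1,\dots,h_s)}=\Delta_{h_1}\cdots\Delta_{h_s}$. Finally, $\mathcal I(T)$ is the $\sigma$-algebra of invariant sets.

\section{Main results}

Let $p_1,\dots,p_\ell\in\R[t]$ have maximal degree $d$. Identify a polynomial modulo constants with its coefficient vector in $\R^d$. Let $V$ be the span of the $p_i$, and put
\[
\delta_V(R)=\min\{\operatorname{dist}(a,V): a\in\Z^d,\ 0<|a|\le R\}.
\]

\begin{definition*}
Following \cite{KK}, the family is \emph{strongly independent} if no nontrivial real linear combination of its members lies in $\Q[t]+\R$. Equivalently, $\dim V=\ell$ and $\delta_V$ is positive. We call it \emph{weakly Diophantine} if, in addition, for every $\varepsilon>0$ and all sufficiently large $R$,
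\begin{equation}\label{E:dio}
\delta_V(R)\ge \exp\big(-\exp((\log R)^{\varepsilon})\big).
\end{equation}
\end{definition*}

\begin{examples*}
A strongly independent family with algebraic coefficients, such as $\{\sqrt2t^3+t^2,\sqrt3t^3-t\}$, satisfies $\delta_V(R)\gg R^{-C}$ by Liouville's inequality. For $d>\ell$, almost every $\ell$-tuple of degree $d$ satisfies such a bound, by the Borel--Cantelli lemma. Condition \eqref{E:dio} also admits many Liouville numbers. For instance, it holds for $\{t^2+\alpha t,\ t^4+\alpha t^3\}$ with $\alpha=\sum_k10^{-k!}$.
\end{examples*}

\begin{theorem}\label{T:main}
Let $p_1,\dots,p_\ell$ be a weakly Diophantine family and $(X,\mathcal B,\mu,T)$ a system. Let $f_i\in L^{r_i}(\mu)$, where $1<r_i\le\infty$ and $\sum_i1/r_i<1$. Then for almost every $x$,
\begin{equation}\label{E:main}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^\ell f_i\big(T^{\fl{p_i(n)}}x\big)=\prod_{i=1}^\ell\E(f_i\,|\,\mathcal I(T))(x).
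\end{equation}
\end{theorem}

Applying the theorem to a countable dense set of continuous functions, and to indicator functions, gives pointwise forms of the topological and recurrence results of \cite{KK}.

\begin{corollary}\label{C:app}
Let $p_1,\dots,p_\ell$ be weakly Diophantine.
\begin{enumerate}
\item If $T$ is a homeomorphism of a compact metric space and $\mu$ is ergodic, then for almost every $x$ the sequence $(T^{\fl{p_1(n)}}x,\dots,T^{\fl{p_\ell(n)}}x)_n$ is equidistributed for $\mu^{\otimes\ell}$.
\item In any system, for $A\in\mathcal B$ and almost every $x\in A$, the set of $n$ with $T^{\fl{p_i(n)}}x\in A$ for all $i$ has density $\E(\one_A|\mathcal I(T))(x)^\ell>0$.
\end{enumerate}
\end{corollary}

\subsection{Convergence along primes}

\begin{theorem}\label{T:primes}
Theorem~\ref{T:main}, and hence Corollary~\ref{C:app}, remains true when $n$ is averaged over the primes up to $N$.
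\end{theorem}

\begin{remark*}
One expects \eqref{E:main} for every strongly independent family. We have not been able to remove \eqref{E:dio}, which is used only in Proposition~\ref{P:waves}. When it fails, rational points stay close to $V$ over very long ranges of $N$. Heuristically, one then meets averages along linear patterns, whose pointwise convergence in general systems is open. We also do not treat commuting transformations.
\end{remark*}

\section{Background Material}

\subsection{Orders of magnitude}
Let $N$ be a large integer. A quantity is
\begin{itemize}
\item \emph{narrow} if it is at most $(\log\log N)^{O(1)}$;
\item \emph{tame} if it is at most $\exp((\log\log N)^{O(1)})$;
\item \emph{large} if its modulus is at least the reciprocal of a tame quantity.
\end{itemize}
A tame quantity raised to a narrow power is tame, and tame quantities are $N^{o(1)}$. The letter $K$ denotes a tame quantity that may change from line to line. Two functions \emph{correlate} if the average of their product is large.

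All statements are uniform. The constants in a conclusion depend only on those in the hypotheses and on the polynomials $p_i$, and $N$ is sufficiently large in terms of them. We often pigeonhole over a tame number of choices.

\subsection{Nilmanifolds}
We use the notions of Mal'cev basis, complexity and right invariant metric from \cite[Section~2]{Le}. Groups are connected and simply connected, and $G=G_{(1)}\supset G_{(2)}\supset\cdots$ is the lower central series. \emph{All nilmanifolds $G/\Gamma$ below have bounded step, narrow dimension and tame complexity. All functions on them are $1$-bounded with tame Lipschitz constant.}

A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ of tame size with $\eta(\Gamma)\subset\Z$. If $G$ has step at most $s$, then $F$ has \emph{vertical frequency} $\xi$ if $F(zx)=e(\xi(z))F(x)$ for $z\in G_{(s)}$, where $\xi$ has tame size.

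A map $h:\Z^a\to G$ is \emph{polynomial} if $\log h$ is a polynomial of bounded degree $k$. It is then a polynomial sequence for the filtration $G_i=G_{(\lceil i/k\rceil)}$. A \emph{nilsequence} is a function $F(h(v)\Gamma)$.

We use the following standard facts. Their quantitative forms lose only a power that is polynomial in the dimension; see \cite[Appendices A and B]{Le} and \cite[Appendix B]{LSS}.
\begin{enumerate}
\item[(N1)] There are tamely many such nilmanifolds. The class is closed under products, under passing to kernels of horizontal characters, and under quotients by terms of the lower central series. It contains every $G/\Gamma$ of bounded step and narrow dimension whose Lie algebra has a basis with rational structure constants of tame height in which $q\Z^{\dim G}\subset\log\Gamma\subset q^{-1}\Z^{\dim G}$, with $q$ tame.
\item[(N2)] Translations by elements with tame coordinates have tame Lipschitz constants. For large $\varepsilon$, balls of radius $\varepsilon$ have large measure, and there is a partition of unity by tamely many functions supported in such balls.
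\item[(N3)] For large $\varepsilon$, every function is uniformly within $\varepsilon$ of a sum of tamely many functions with vertical frequencies.
\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.2 and Lemma B.5]{LSS}}]\label{T:LSS}
Let $f:[M]\to\mathbb C$ be $1$-bounded. If $\|f\|_{U^s[M]}$ is large for a bounded $s$, then $f$ correlates with a nilsequence. Conversely, if $f$ correlates with a nilsequence, then $\|f\|_{U^s[M]}$ is large for some $s$ depending only on its step and degree.
\end{theorem}

Let $B=[N_1]\times\dots\times[N_a]$, with $a$ bounded and each $N_i$ at least a fixed positive power of $N$. A real polynomial $\sum c_{\mathbf k}v^{\mathbf k}$ is \emph{flat} if $\|c_{\mathbf k}\|\le K\prod_iN_i^{-k_i}$ for all $\mathbf k\neq0$.

\begin{theorem}[{\cite[Theorem 4]{Le}}]\label{T:Leng}
Let $G$ have step at most $s$ and let $F$ have vertical frequency $\xi$. Suppose that $\E_{v\in B}F(h(v)\Gamma)$ is large. Then there are horizontal characters $\eta_1,\dots,\eta_r$, $r\le\dim G$, such that each $\eta_i\circ h$ is flat and $\xi$ vanishes on $G'_{(s)}$, where $G'=\bigcap_i\ker\eta_i$.
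\end{theorem}

Leng uses the binomial basis; multiplying the $\eta_i$ by a bounded integer gives this form. For $G=\R$ the theorem is Weyl's inequality.

\subsection{Box norms}\label{S:box}
Put $H=N^d$. Fix an integer $Z\ge N^{d+1}$, and let
\[
\LL=Z^{-1}\Z,\qquad I_\lambda=\LL\cap(0,N^\lambda].
\]
On $\LL$ we write $\int=(ZH)^{-1}\sum$, and on $\LL\times\Z$ we write $\int=(ZHN)^{-1}\sum$. All functions on these groups are $1$-bounded. Their supports, and all shifts, are confined to $|y|\le KH$, $|n|\le KN$.

Below, $b_i$ always denotes a $1$-bounded function that does not depend on $h_i$. For $h^0,h^1$ and $\omega\in\{0,1\}^s$ put $h^\omega=(h_i^{\omega_i})_i$. For any product measure, $s$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{E:CS}
\Big|\E_h\phi(h)\prod_{i=1}^sb_i(h)\Big|^{2^s}\le\E_{h^0,h^1}\prod_{\omega}\CC^{s-|\omega|}\phi(h^\omega).
\end{equation}
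Let $\nu_1,\dots,\nu_s$ be finitely supported probability measures; a finite multiset stands for its uniform measure. We say that $f$ is \emph{biased along} $(\nu_1,\dots,\nu_s)$ if, for some $b_i$,
\[
\int\E_{h_i\sim\nu_i}f(p+h_1+\dots+h_s)\prod_ib_i(p,h)\,dp\quad\text{is large.}
\]
By \eqref{E:CS} in one direction, and by fixing $h^0$ in the other, this is equivalent to largeness of the box norm
\[
\int\E_{h^0,h^1}\Delta_{h^0,h^1}f,\qquad \Delta_{h^0,h^1}f(p)=\prod_\omega\CC^{s-|\omega|}f\Big(p+\sum_ih_i^{\omega_i}\Big).
\]
Bias persists when $\nu_i$ is replaced by $\nu_i'$ in each of the following cases.
\begin{enumerate}
\item[(B1)] $\nu_i\le K\nu_i'$ and $s\ge2$. (Absorb the density into another $b_j$.)
\item[(B2)] $\nu_i$ is an average of translates of $\nu'_i$, up to a sufficiently small error in total variation. (Fix the translate and shift $p$.) In particular, intervals may be shortened.
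\item[(B3)] $\nu_i'=\nu_i*\tau$, and $\int|f(p+t)-f(p)|\,dp$ is sufficiently small for $t\in\operatorname{supp}\tau$. (Given $h_i+t$, draw $h_i$ from its conditional law, and then fix this random choice.)
\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.10]{KKL}}]\label{T:KKL}
Let $c_i(h)=\sum_{\mathbf u\in\{0,1\}^r}\gamma_{i,\mathbf u}h^{\mathbf u}$, $1\le i\le S$, be multilinear polynomials of degree less than $d$ with bounded coefficients in $\LL$, where $r$ and $S$ are bounded. Let $W$ be supported in $[-KH,KH]\times[N]$. Suppose that, for a large proportion of $h\in[\pm N]^r$, the function $W$ is biased along the progressions $(c_i(h),1)\cdot[\pm N]$, $1\le i\le S$. Then $W$ is biased along a bounded number of copies of each of the multisets
\[
E_i=(\gamma_{i,0},1)\cdot[\pm N]+\sum_{\mathbf u\ne0}(\gamma_{i,\mathbf u},0)\cdot[\pm N^{|\mathbf u|+1}].
\]
\end{theorem}

The statement in \cite{KKL} concerns a square in $\Z^2$. To apply it, identify $\LL$ with $\Z$ and fill the square with translates of $W$ spaced $CN$ apart in the second variable. For a sufficiently big constant $C$, no cube in either box norm meets two translates.

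\subsection{Ergodic theory and primes}

\begin{theorem}[\cite{Bo1,MT,Tr}]\label{T:max}
Let $T_1,\dots,T_d$ be commuting invertible measure preserving transformations and let $r>1$. The operator $f\mapsto\sup_N|\E_{n\in[N]}T_1^nT_2^{n^2}\cdots T_d^{n^d}f|$ is bounded on $L^r$. The same holds for averages over primes.
\end{theorem}

Let $\Lambda$ be the von Mangoldt function, and put $\Lambda_w(n)=\prod_{p\le w}\frac p{p-1}\one_{p\nmid n}$.

\begin{theorem}\label{T:Lambda}
For $w=\exp((\log\log N)^2)$ and all $s,A$, we have $\|\Lambda-\Lambda_w\|_{U^s[N]}\ll_{s,A}(\log N)^{-A}$.
\end{theorem}

For $w=\exp((\log N)^{1/10})$ this follows from \cite[Section~5]{Le} and Siegel's theorem. Decreasing $w$ costs $O(w^{-c})$, with $c>0$ depending on $s$; see \cite{TT} and \cite[Section~4]{KMTT}.

\section{Equidistribution Results}\label{S:equi}

Fix $m\in\{0,\dots,d\}$ and $L=\fl{N^c}$, where $0<c\le1/2$ is constant. The variable $v=(u,n)$ ranges over $B=[L]^a\times[N]$, where $a\ge1$ is bounded. Put
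\[
v^0=(1,\dots,1,0),\qquad v^1=(0,\dots,0,m).
\]
A polynomial map $h$ is \emph{pinched} if $h(v^0)=h(v^1)$. Note that
\begin{equation}\label{E:flat}
\|\psi(v^0)-\psi(v^1)\|\le K/L\quad\text{for every flat polynomial }\psi.
\end{equation}
A \emph{mild phase} is a function $e(\beta\cdot v)$ with $\beta_i=(a_i+k_i/N_i)/q$, where $N_i$ is the $i$-th side of $B$ and $a_i,k_i,q$ are tame integers. There are tamely many mild phases.

A \emph{rule} is a composition of boundedly many maps
\begin{equation}\label{E:rule}
z\mapsto\Pi(z,\rd z),
\end{equation}
where $\Pi$ is a real polynomial map of bounded degree between spaces of narrow dimension. We apply rules to polynomial maps $h$ through the coefficient vector of $\log h$.

\begin{lemma}\label{L:fact}
Let $G$ have step at most $s$, where $s\ge1$, and let $F$ have vertical frequency $\xi$. Let $\eta=(\eta_1,\dots,\eta_r)$ be horizontal characters such that $\eta\circ h$ is flat and $\xi$ vanishes on $G'_{(s)}$, where $G'=\ker\eta$. Suppose that a $1$-bounded function $D$ correlates with $F(h(v)\Gamma)$.

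Then $D$ correlates with $e(\beta\cdot v)F'(h'(v)\Gamma')$, where the phase is mild and the nilsequence has step at most $s-1$. The map $h'$ is obtained from $h$ by one of tamely many rules, and it is pinched if $h$ is.
\end{lemma}

\begin{proof}
We may assume that the $\eta_i$ are linearly independent. Let $\sigma:\R^r\to\mathfrak g$ be a rational right inverse of $d\eta$ of tame height. Write $\eta\circ h=\psi+\rho$, where $\rho$ is obtained by rounding every coefficient. Put
\[
\varepsilon=\exp(\sigma\psi),\qquad\gamma=\exp(\sigma\rho),\qquad h_1=\varepsilon^{-1}h\gamma^{-1}.
\]
Then $h_1$ takes values in $G'$. If $h$ is pinched, the integer vector $\rho(v^0)-\rho(v^1)=\psi(v^1)-\psi(v^0)$ has size at most $K/L$, so it vanishes. Hence $h_1$ is pinched.

The Mal'cev coordinates of $\exp(\sigma b)^{-1}\exp(\sigma(b+b'))$ are polynomials in $(b,b')$. They vanish at $b'=0$, and their coefficients are rational with a tame common denominator $q$. Hence, on each residue class of $v$ modulo $q$, we have $\gamma(v)\Gamma=\gamma_0\Gamma$ for some $\gamma_0=\exp(\sigma b)$ with $b\in[q]^r$. By flatness, $\varepsilon$ has tame size and is nearly constant on the boxes of a partition of $B$ into tamely many boxes.

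It follows that there are a residue class $P$ in one box, and an element $\varepsilon_0$ of tame size, such that $\one_PD$ correlates with
\[
F\big(\varepsilon_0\gamma_0\cdot\gamma_0^{-1}h_1(v)\gamma_0\,\Gamma\big).
\]
Approximating $\one_P$ in $L^1$ by its Fourier series, we may replace it by a mild phase. The subgroup $G'$ is normal, and $F(\varepsilon_0\gamma_0\,\cdot)$ is invariant under $G'_{(s)}$. So we take for $h'$ the image of $\gamma_0^{-1}h_1\gamma_0$ in $G'/G'_{(s)}$. The rule depends only on $G/\Gamma$, $\eta$ and $b$.
\end{proof}

\begin{lemma}\label{L:step}
Let $s\ge1$, and suppose that a nilsequence $\Psi$ of step at most $s$ correlates with $F(h(v)\Gamma)$. Then $\Psi$ correlates with a mild phase times a nilsequence $F'(h'(v)\Gamma')$ of step at most $s$. The map $h'$ is obtained from $h$ by one of tamely many rules, and it is pinched if $h$ is.
\end{lemma}

\begin{proof}
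Suppose that $G$ has step $t>s$. By (N3) we may assume that $F$ has a vertical frequency $\xi$. Apply Theorem~\ref{T:Leng} to the product of the two nilsequences, and let $J$ be the common kernel of the resulting characters. The group of $\Psi$ has trivial $t$-th term, so $\xi$ vanishes on $G'_{(t)}$, where $G'$ is the projection of $J$ to $G$.

The subgroup $G'$ is the common kernel of those rational combinations of the characters that depend only on $G$. By Cramer's rule, these have a basis consisting of tame integer combinations, whose compositions with $h$ are flat. Lemma~\ref{L:fact} lowers the step to $t-1$. Absorb the mild phase into $\Psi$ and repeat.
\end{proof}

The next proposition is the reason for introducing pinched maps.

\begin{proposition}\label{P:pinch}
Let $Q\in\R[n]$ have bounded degree. Suppose that $e(Q(n))$ correlates with $e(\beta\cdot v)F(h(v)\Gamma)$, where the phase is mild and $h$ is pinched. Then $\|q(Q(m)-Q(0))\|\le K/L$ for some tame integer $q\ge1$.
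\end{proposition}

\begin{proof}
By Lemma~\ref{L:step} with $s=1$ and by (N3), we may assume that $F(h(v)\Gamma)=e(\psi(v))$ for a pinched real polynomial $\psi$. By Weyl's inequality, a nonzero tame integer multiple of $Q+\beta\cdot v+\psi$ is flat. Now apply \eqref{E:flat}. The polynomial $\psi$ contributes nothing, and $\beta\cdot(v^0-v^1)$ is within $K/L$ of a rational with tame denominator.
\end{proof}

\begin{lemma}\label{L:match}
Let $G$ and $\tilde G$ have step at most $s$, where $s\ge1$. Let $F$ have vertical frequency $\xi$, and let $h$ be pinched. Suppose that $F(h(v)\Gamma)$ correlates with $\tilde F(g(v)\tilde\Gamma)$.

Then there is a pinched map $h^*$ into $G$, obtained from $g$ alone by one of tamely many rules, with the following property. For every $z\in G$, the function $F\otimes\overline F$ and the map $(h,h^*z)$ satisfy the hypotheses of Lemma~\ref{L:fact} for suitable characters of $G\times G$.
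\end{lemma}

\begin{proof}
We may assume that $\tilde F$ has a vertical frequency. Theorem~\ref{T:Leng} gives characters of $G\times\tilde G$ with common kernel $J$. Choose tame integer combinations $(\eta_i,\tilde\eta_i)$, $1\le i\le r$, of these characters with two properties. The $\eta_i$ form a basis for the span of the $G$-components. For $i\le r_0$ we have $\tilde\eta_i=0$, and these pairs form a basis for the combinations that depend only on $G$.

Let $G^0=\ker(\eta_1,\dots,\eta_r)$ and $G^1=\ker(\eta_1,\dots,\eta_{r_0})$. Then $G^0\times\{1\}\subset J$, and $G^1$ is the projection of $J$. Lifting elements of $G^0$ to $G^0\times\{1\}$ and elements of $G^1$ to $J$, we obtain
\begin{equation}\label{E:petal}
\xi([w_1,\dots,w_s])=0\quad\text{if all $w_j\in G^1$ and some $w_j\in G^0$.}
\end{equation}

Put $\phi=-\tilde\eta\circ g$, so that $\eta\circ h-\phi$ is flat. Since $h$ is pinched, \eqref{E:flat} shows that $\phi(v^0)-\phi(v^1)$ is within $K/L$ of $\Z^r$. Hence the pinched polynomial
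\[
\phi^*(v)=\phi(v)-\big(\phi(v^0)-\phi(v^1)\big)u_1
\]
differs from $\phi$ by a flat one. Let $h^*=\exp(\sigma\phi^*)$, where $\sigma$ is a right inverse of $d\eta$ as above.

Consider the characters $(\eta_i,-\eta_i)$, $i\le r$, and $(\eta_i,0)$, $i\le r_0$. Their compositions with $(h,h^*z)$ are flat. Their common kernel consists of the pairs of elements of $G^1$ that agree modulo $G^0$. The form in \eqref{E:petal} is multilinear on $G/G_{(2)}$. So \eqref{E:petal} and telescoping show that $(\xi,-\xi)$ vanishes on the $s$-th term of this kernel.
\end{proof}

A family $(h_y)_{y\in\LL}$ of polynomial maps is \emph{explicit} if $h_y$ is obtained from $y$ by a rule. The next lemma uses a familiar construction for removing integer parts; compare \cite{BL} and \cite[Appendix C]{GTZ}.

\begin{lemma}\label{L:rep}
Let $(h_y)$ be explicit and let $F$ be given. The set of $y$ for which $h_y$ is pinched can be divided into tamely many parts, on each of which
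\[
F(h_y(v)\Gamma)=\tilde F(\tilde h(y,v)\tilde\Gamma).
\]
Here $\tilde h$ is polynomial in $(y,v)$, and $\tilde h(y,\cdot)$ is pinched for every $y$.
\end{lemma}

\begin{proof}
Take coordinates in the linear space of pinched $\mathfrak g$-valued polynomials. On the set in question we then have $h_y=\Theta(\zeta(y),\cdot)$, where $\zeta$ is a rule, $\Theta$ is polynomial, and $\Theta(\zeta,\cdot)$ is pinched for all $\zeta$. We remove the last step $\zeta=\Pi(z,\rd z)$, $z\in\R^r$, of the rule, keeping this form. Repeating this proves the lemma.

Let $\mathcal G$ be the group of polynomial maps $\R^r\to G$ adapted to the filtration $G_{(\lceil i/k\rceil)}$, with $k$ a sufficiently big constant. Let $\tilde G=\mathcal G\rtimes\R^r$, with product $(p,t)(p',t')=(p\cdot p'(\cdot+t),t+t')$. Let $\tilde\Gamma$ consist of the pairs with $p(\Z^r)\subset\Gamma$ and $t\in\Z^r$. This group has bounded step and narrow dimension. The products of Mal'cev basis vectors with binomial polynomials, together with the coordinate translations, form a basis as in (N1).

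Divide the $y$ according to a cube $U$ of side $1/4$ containing $\rd z-z$. Choose a Lipschitz function $\chi$ equal to $1$ on $U$ and supported in a cube of side $1/2$. Define
\[
\tilde F((p,t)\tilde\Gamma)=\sum_{b\in\Z^r-t}\chi(b)F(p(b)\Gamma),\qquad
\tilde\Theta(z,v)=\big(b\mapsto\Theta(\Pi(z,z+b),v),\ z\big).
\]
The function $\tilde F$ is well defined and has tame Lipschitz constant by (N2). The map $\tilde\Theta$ is polynomial and is pinched for every $z$. When $\rd z-z\in U$, we have $\tilde F(\tilde\Theta(z,v)\tilde\Gamma)=F(\Theta(\Pi(z,\rd z),v)\Gamma)$.
\end{proof}

A \emph{weight} is a function $W(y,v)$, supported in $|y|\le KH$, such that each $W(y,\cdot)$ is a nilsequence. The dependence on $y$ is arbitrary. The weight is \emph{pinched} if each $W(y,\cdot)$ is a mild phase times a nilsequence given by a pinched map.

Fix a scale $M\le H$. The word \emph{piecewise} refers to a partition of $\LL$ into intervals, at most $K$ of which meet any interval of length $M$. A piecewise nilsequence in $(y,v)$ is \emph{pinched} if on each piece it has the form $e(\beta\cdot v)F(h(y,v)\Gamma)$, with a mild phase and with $h(y,\cdot)$ pinched for every $y$.

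\begin{proposition}\label{P:lin}
Let $D(y,n)$ be $1$-bounded and supported in $|y|\le KH$. Assume the following.
\begin{enumerate}
\item[(C)] Every weight that correlates with $D$ correlates with a piecewise nilsequence $\Phi(y,n)$.
\end{enumerate}
If a pinched weight $W$ correlates with $D$, then so does a pinched piecewise nilsequence. If $W$ does not depend on $v$, then \textup{(C)} is needed only for weights that do not depend on $v$.
\end{proposition}

\begin{proof}
Consider the following statement.
\begin{enumerate}
\item[$(*_s)$] There are a set $Y\subset\LL$ of large measure, a mild phase, a piecewise explicit family $(g_y)$ in a fixed nilmanifold, and a fixed nilmanifold $G/\Gamma$ of step at most $s$, with this property. For each $y\in Y$ the map $g_y$ is pinched, and $D(y,\cdot)$ correlates with
\begin{equation}\label{E:star}
e(\beta\cdot v)\,E_y(g_y(v))\,F_y(h_y(v)\Gamma)
\end{equation}
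for some functions $E_y,F_y$ and some pinched map $h_y$.
\end{enumerate}
By pigeonholing, $(*_s)$ holds for some bounded $s$, with trivial $g_y$. We show that $(*_s)$ implies $(*_{s-1})$ for $s\ge1$. We shrink $Y$ without comment to make the tamely many choices independent of $y$.

By (N3), assume that $F_y$ has a vertical frequency. Multiply \eqref{E:star} by $\one_Y(y)$ and a unimodular function of $y$, to obtain a weight that correlates with $D$. By (C), for $y\in Y$ the nilsequence $F_y(h_y(v)\Gamma)$ correlates with
\[
e(\beta\cdot v)E_y(g_y(v))\Phi(y,n).
\]
This is a nilsequence in $v$ whose polynomial map is piecewise explicit. By Lemma~\ref{L:step} we may replace it by one of step at most $s$, whose map is still piecewise explicit. Lemma~\ref{L:match} now gives a piecewise explicit family of pinched maps $h_y^*$.

By invariance of Haar measure,
\[
\|F_y\|_2^2\,F_y(h_y(v)\Gamma)=\int_{G/\Gamma}F_y(h^*_y(v)x)\cdot F_y(h_y(v)\Gamma)\overline{F_y(h^*_y(v)x)}\,dx.
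\]
The factor $\|F_y\|_2^2$ is large by (N2). So one point $x=z\Gamma$ preserves the correlation with $D(y,\cdot)$ for a large set of $y$. Absorb $F_y(h_y^*z\Gamma)$ into $E_y(g_y)$, and apply Lemma~\ref{L:fact} to the remaining product. This gives $(*_{s-1})$.

Thus $(*_0)$ holds. By a partition of unity we may take $E_y$ independent of $y$. Apply Lemma~\ref{L:rep} on each piece and keep the best part. We obtain a pinched piecewise nilsequence $\Sigma$ such that $\tau(y)=\E_v\Sigma(y,v)D(y,n)$ is large on a set of large measure.

The weight $\overline\tau\Sigma$ correlates with $D$. Apply (C) to it and fix $v$. Then $\tau$ correlates with a piecewise nilsequence $\phi(y)$, and $\phi\Sigma$ is the required function. If $W$ does not depend on $v$, only this last paragraph is needed, with $\Sigma=1$.
\end{proof}

\section{Proof of main results}

Fix a weakly Diophantine family. Choose a basis of the additive group generated by its coefficients, round each basis element to $\LL$, and extend additively. This turns $p_i-p_i(0)$ into $P_i\in\LL[n]$, with
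\begin{equation}\label{E:round}
|p_i(n)-p_i(0)-P_i(n)|\ll1/N\qquad(n\in[N]).
\end{equation}
A fixed integer combination of coefficients of the $P_i$ is zero if it is zero for the $p_i$, and otherwise has size $\asymp1$. Put $p_0=P_0=0$.

A function on $\LL$ is \emph{admissible} if it is $1$-bounded, is supported in $|y|\le KH$, and has total variation at most $K$ on every unit interval. For a rational $\alpha$ with tame denominator, let
\[
\CS(f_0,\dots,f_\ell)=\int\E_{n\in[N]}\,e(\alpha n)\prod_{i=0}^\ell f_i(x+P_i(n))\,dx.
\]

\begin{theorem}\label{T:inv}
There is a constant $\kappa>0$ such that, if $f_0,\dots,f_\ell$ are admissible and $\CS(f_0,\dots,f_\ell)$ is large, then $\int|\E_{t\in I_\kappa}f_i(y+t)|\,dy$ is large for every $i$.
\end{theorem}

The setting is symmetric in the indices $0,\dots,\ell$. We may permute them and subtract the new $P_0$ from every $P_i$, without changing $V$. Passing to a subset of the indices replaces $V$ by a subspace, which preserves \eqref{E:dio}.

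\subsection{Control of a weight}

\begin{proposition}\label{P:control}
Let $1\le j\le\ell$ and $d_j=\min_{i<j}\deg(P_j-P_i)$. For $i\le j$, let $W_i(y,n)$ be supported in $|y|\le KH$, with each $W_i(y,\cdot)$ an average of nilsequences. Suppose that $W_j$ is $K$-Lipschitz in $y$, and that it does not depend on $n$ if $d_j=1$. If
\[
\int\E_{n\in[N]}\prod_{i\le j}W_i(x+P_i(n),n)\,dx
\]
is large, then $W_j$ correlates with a piecewise nilsequence in $(y,n)$ at scale $N^{d_j}$.
\end{proposition}

\begin{proof}
We use Bergelson's PET induction \cite{Be}, tracking leading coefficients as in \cite{Pe,KKL}. Put $W=W_j\one_{[N]}(n)$. Call a sequence \emph{structured} if it is an average of products of a nilsequence and the indicator of an interval. Such indicators are approximated in $L^1$ by functions on a circle. So Theorem~\ref{T:LSS} gives a fixed $s\ge2$ with the following property, for $1$-bounded $R$ supported in $[N]$:
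\begin{equation}\label{E:elim}
\text{if $R$ correlates with a structured sequence, then }\ \E_{h'\in[\pm N]^s}\frac1N\sum_n\Delta_{h'}R(n)\ \text{ is large.}
\end{equation}
The last expression is always nonnegative. The same $s$ works for bounded products of shifts of our structured sequences, since the step and degree do not increase.

\smallskip
\emph{Reduction to linear positions.} At each stage we have a large average
\[
\E_{h\in[\pm N]^r}\int\frac1N\sum_n\prod_AW_A^h(x+A(n,h),n)\,dx,
\]
where $A$ runs over finitely many polynomials, called \emph{positions}. Each $W_A^h(y,\cdot)$ is structured. Positions whose difference does not involve $n$ are merged. One position $A_*$ carries exactly $W$ or $\overline W$. We maintain the following property:
\begin{equation}\label{E:lead}
\text{for $A\ne A_*$, the leading term $c(h)n^k$ of $A_*-A$ has $k\ge1$ and $k+\deg c\ge d_j$.}
\end{equation}
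This holds at the start. Suppose that $k=\max_A\deg_n(A_*-A)\ge2$, and choose a position $A_b$ attaining the maximum. Shift $x$ by $-A_b$ and apply \eqref{E:elim}. The new positions are $(A-A_b)(n+\omega\cdot h',h)$, for $A\ne A_b$ and $\omega\in\{0,1\}^s$. The new distinguished position is $A_*-A_b$.

To check \eqref{E:lead}, put $U=A_*-A_b$ and $U'=A-A_b$, and consider $U(n)-U'(n+\omega\cdot h')$. If $\omega=0$ or $\deg_n(U-U')=k$, its leading term is that of $A_*-A$. Otherwise $U$ and $U'$ have the same leading term $c(h)n^k$. The coefficient of $n^{k-1}$ is then $-kc(h)\,\omega\cdot h'$ plus terms free of $h'$. So \eqref{E:lead} persists.

After any such step, $A_*$ has maximal degree in $n$. At later steps we take $A_b\neq A_*$ of minimal degree, and among these we maximize $\deg_n(A_*-A_b)$. This choice attains the maximum $k$. List the numbers of distinct leading coefficients in each degree, starting from the highest. This list, the \emph{type} of the family, decreases lexicographically. So after boundedly many steps every difference $A_*-A$ has the form $c_A(h)n$ plus terms free of $n$, where $c_A\neq0$ and $\deg c_A\ge d_j-1$.

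Each $c_A$ is multilinear. Indeed, $A_*-A$ is a signed sum of polynomials $P_i(n+\omega\cdot h)$ with $\omega\in\{0,1\}^r$. Up to a multinomial factor, its coefficient of $n^bh^{\mathbf u}$ therefore depends only on $b+|\mathbf u|$ and the support of $\mathbf u$. A term $nh^{\mathbf u}$ with some $u_i\ge2$ would thus produce a term of degree two in $n$.

\smallskip
\emph{Concatenation.} Shift $x$ by $-A_*$. As a function on $\LL\times\Z$, the factor at position $A$ is structured along every line of direction $(c_A(h),1)$. Its multiplicative derivatives have the same property. We remove these factors in turn by \eqref{E:elim}. For a large proportion of $h$, the function $W$ is then biased along $s$ copies of each progression $(c_A(h),1)\cdot[\pm N]$.

Theorem~\ref{T:KKL} gives bias along copies of the multisets $E_A$. We convert each of them into $I_{d_j}\times[N]$. Let $b=\deg c_A$, and let $\varepsilon$ be large but sufficiently small.
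\begin{itemize}
\item Suppose that $b\ge1$. By (B2), keep only $(\gamma_0,1)\cdot[\pm N]+(\gamma,0)\cdot[\pm N^{b+1}]$, where $\gamma$ is a coefficient of degree $b$ with $|\gamma|\asymp1$. By (B3), convolve with the uniform measure on $(\LL\cap[0,\varepsilon])\times\{0\}$.
\item Suppose that $b=0$. Then $d_j=1$, so $W_j$ does not depend on $n$. By (B3), convolve with the uniform measure on $(\LL\cap[0,\varepsilon])\times[\varepsilon N]$.
\end{itemize}
In both cases the resulting measure is at most $K$ times the uniform measure on a box with sides $\asymp N^{b+1}$ and $\asymp N$. Since $b+1\ge d_j$, (B1) and (B2) show that $W$ is biased along $S$ copies of $I_{d_j}\times[N]$, for some bounded $S$.

\smallskip
\emph{The inverse theorem.} Fix the base point $(y,n)$ in the definition of bias. Transfer the restriction of $W$ to $(y,y+SN^{d_j}]\times[N]$ to $\Z$ by the map $(y',n')\mapsto10SNZy'+n'$. This map is injective on the relevant range, and the image of $I_{d_j}\times[N]$ has density $\gg1$ in an interval. By \eqref{E:CS}, the transferred function has large $U^S$ norm for a large set of $y$. Fix $y$ modulo $SN^{d_j}$ by pigeonholing, apply Theorem~\ref{T:LSS} on each of the resulting intervals, and adjust by unimodular constants.
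\end{proof}

\subsection{Elimination of functions}

Let $m$ and $L$ be as in Section~\ref{S:equi}.

\begin{lemma}\label{L:merge}
Let $g_0,\dots,g_\ell$ be admissible, let $Q\in\R[n]$ have degree at most $d$, and suppose that $\int\E_ne(Q(n))\prod_ig_i(x+P_i(n))\,dx$ is large. Assume that $m=0$, or that $g_1,\dots,g_\ell$ change value at most $K$ times on each interval of length $L^2$. Then for every $0\le k<\ell$ there are pinched weights $W_0,\dots,W_k$ such that
\[
\int\E_n\,e(Q(n))\prod_{i\le k}\E_uW_i(x+P_i(n),u,n)\,dx
\]
is large. If $\deg(P_i-P_j)=d$ whenever $i\le k<j$, we may take $W_i(y,v)=g_i(y)\Phi_i(y,v)$, with $\Phi_i$ a nilsequence in $(y,v)$.
\end{lemma}

\begin{proof}
For $j>k$, let $j^-$ be the least $i<j$ that minimizes $\deg(P_j-P_i)$. Put $R_j=P_j-P_{j^-}$, which has degree $d_j$. Define $a_i=0$ for $i\le k$, and
\[
a_j=a_{j^-}+R_j(m)u_j+t_j\qquad(j>k),
\]
where $u_j\in[L]$ and $t_j\in\LL\cap[0,\varepsilon]$. For a large but sufficiently small $\varepsilon$, the hypotheses allow us to replace each $P_j(n)$ by $a_j+P_j(n)$ and to average over all $u_j,t_j$.

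Start with $W_i=g_i$. We remove the indices $j=\ell,\dots,k+1$ in turn, keeping
\begin{equation}\label{E:stage}
\E_{(u_i,t_i)_{k<i\le j}}\int\E_n\,e(Q(n))\prod_{i\le j}\E_uW_i(x+a_i+P_i(n),u,n)\,dx
\end{equation}
large. Each weight has its own variables $u$. Removing $j$ will change only $W_{j^-}$.

Write \eqref{E:stage} as $\int\E_vW_j(y,v)D(y,n)\,dy$. We check that $D$ has property (C) at scale $N^{d_j}$. Let $W$ be a weight correlating with $D$, and fix $u_i,t_i$ for $i<j$. The variables $u_j,t_j$ occur only in the $j$-th factor, and
\[
\E_{u_j,t_j,u}W(y+R_j(m)u_j+t_j,u,n)
\]
is $K$-Lipschitz in $y$. Apply Proposition~\ref{P:control} to this function, and then fix $u_j,t_j$. This proves (C), with the restriction that $W$ must not depend on $v$ if $d_j=1$. The restriction is harmless. If $d_j=1$, the minimality in the definition of $j^-$ shows that no later index $j'$ has $(j')^-=j$, so $W_j=g_j$.

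By Proposition~\ref{P:lin}, we may replace $W_j$ by a pinched piecewise nilsequence $\Phi$. We may assume that its pieces have length at most $N^{d_j}$. At a small cost, replace their indicators by cutoffs with Lipschitz constant $K/N^{d_j}$. Fix $t_j$. If $y$ is the argument of $W_{j^-}$, the $j$-th factor is now the average over $u,u_j$ of
\[
\Phi\big(y+t_j+R_j(m)u_j+R_j(n),\,u,\,n\big).
\]
The first argument takes the same value at $(u_j,n)=(1,0)$ and at $(u_j,n)=(0,m)$. It is therefore a pinched polynomial in $(u,u_j,n)$.

For fixed $y$ this argument stays in an interval of length $O(N^{d_j})$, so tamely many pieces occur. On that interval each cutoff is a function on a circle of length $O(N^{d_j})$. The contribution of each piece is thus a mild phase times a nilsequence given by a pinched map. For each $y$ choose the best piece, adjust it by a unimodular constant, and absorb it into $W_{j^-}$. This removes $j$.

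If $d_j=d$, there are tamely many pieces in all. We may then choose the same piece for every $y$, and the absorbed factor is a nilsequence in $(y,v)$. This gives the last assertion.
\end{proof}

For $0<\lambda\le1/2$, a \emph{$\lambda$-wave of frequency $\theta$} is a function $e(\theta y)g(y)$ of the following kind. The number $|\theta|$ is tame, and $g$ is admissible and changes value at most $K$ times on each interval of length $N^\lambda$. Bounded products of shifts and conjugates of $\lambda$-waves are $\lambda$-waves.

\begin{proposition}\label{P:waves}
Let $f_0$ be admissible, and let $f_1,\dots,f_\ell$ be $\lambda$-waves of frequencies $\theta_i$. If $\CS(f_0,\dots,f_\ell)$ is large, then $|\theta_i|\le N^{-\lambda/4}$ for all $i$.
\end{proposition}

\begin{proof}
Write $f_i=e(\theta_iy)g_i$ for $i\ge1$, and put
\[
g_0(x)=e\Big(\sum_i\theta_ix\Big)f_0(x),\qquad Q(n)=\alpha n+\sum_i\theta_iP_i(n),\qquad L=\fl{N^{\lambda/2}}.
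\]
For each $m\in[d]$, apply Lemma~\ref{L:merge} with $k=0$, fix $x$, and apply Proposition~\ref{P:pinch}. Each of $Q(1),\dots,Q(d)$ is then within $K/L$ of a rational with tame denominator.

By interpolation there is a tame integer $q\ge1$ such that the vector $q\sum_i\theta_ip_i\in V$ is within $K/L$ of some $a\in\Z^d$. The size of $a$ is tame. By \eqref{E:dio}, we have $\delta_V(R)\ge N^{-o(1)}$ for every tame $R$. Hence $a=0$. Since the $p_i$ are linearly independent modulo constants, $|\theta_i|\le K/L$.
\end{proof}

\subsection{Degree lowering}

We will use the following observation. If $\int|\E_{t\in I_\lambda}G(y+t)e(\theta t)|\,dy$ is large and $|\theta|$ is tame, then $\int G\chi$ is positive and large for some $\lambda$-wave $\chi$ of frequency $\theta$. To see this, choose a partition of $\LL$ into translates of $I_\lambda$ by pigeonholing, and choose a unimodular constant on each translate.

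\begin{proof}[Proof of Theorem~\ref{T:inv}]
We use induction on $\ell$.

\smallskip
\emph{Step 1: there are constants $s$ and $\kappa_0>0$ such that, if $\CS$ is large, each $f_i$ is biased along $s$ copies of $I_d$ and one copy of $I_{\kappa_0}$.}

Relabel so that $i=0$ and so that the indices $j$ with $\deg P_j<d$ are $0,\dots,k$. Then $k<\ell$. Apply Lemma~\ref{L:merge} with $m=0$. For a large proportion of $n$, the function $x\mapsto\prod_{j\le k}f_j(x+P_j(n))$ correlates with a nilsequence. By Theorem~\ref{T:LSS},
\[
\int\E_n\prod_{j\le k}\Delta_hf_j(x+P_j(n))\,dx
\]
is large for a large proportion of $h\in(\LL\cap[-KH,KH])^s$.

For such $h$, the quantity $\int|\E_{t\in I_{\kappa_0}}\Delta_hf_0(y+t)|\,dy$ is large. This is immediate if $k=0$. If $k\ge1$, cut the range of $x$ into intervals of length $N^{d'}$, where $d'=\max_{j\le k}\deg P_j$, and apply the induction hypothesis on each interval that makes a large contribution. Averaging over $h$ and shortening intervals proves Step~1.

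\smallskip
\emph{Step 2.} For $0\le j<\ell$, consider the following statement about admissible functions.
\begin{enumerate}
\item[$(\mathrm I_j)$] For every $\lambda$ there is $\kappa>0$ such that, if $f_{j+1},\dots,f_\ell$ are $\lambda$-waves and $\CS$ is large, then their frequencies have modulus at most $N^{-\kappa}$.
\end{enumerate}
Proposition~\ref{P:waves} is $(\mathrm I_0)$. Let $1\le j\le\ell$ and assume $(\mathrm I_{j-1})$. We prove the following claim, which together with $(\mathrm I_{j-1})$ gives $(\mathrm I_j)$.

\smallskip
\noindent\emph{Claim.} If $f_{j+1},\dots,f_\ell$ are $\lambda$-waves and $\CS$ is large, then $\CS$ remains large when $f_j$ is replaced by a suitable $\lambda'$-wave of frequency zero. Here $\lambda'>0$ depends only on $\lambda$ and the polynomials.

\smallskip
Define the admissible function
\[
F=\E_nF_n,\qquad F_n(y)=e(\alpha n)\prod_{i\ne j}f_i(y+P_i(n)-P_j(n)).
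\]
Then $\CS=\int Ff_j$, so $\CS$ is also large with $\overline F$ in place of $f_j$. By Step~1, $F$ is biased along $r+1$ copies of $I_d$ and one copy of $I_{\lambda_1}$, for some $r\ge0$ and $\lambda_1\le\lambda$. We show that one copy of $I_d$ can be removed, at the price of decreasing $\lambda_1$. Once all have been removed, the observation above proves the claim.

Expand the box norm and fix one set of shifts. This gives admissible functions
\[
G_h(y)=F(y+h_1+\dots+h_r)\prod_{i\le r}b_i(y,h),\qquad h\in I_d^r,
\]
that are biased along $(I_d,I_{\lambda_1})$ for a large proportion of $h$. Call these $h$ \emph{good}.

Let $h$ be good and write $G=G_h$. Fixing the base point in the definition of bias, we find a $1$-bounded function $b$ for which $\int|\E_{t\in I_{\lambda_1}}G(y+t)b(t)|^2dy$ is large. Let $\nu$ be the positive measure on $\R/Z\Z$ with $\int e(\xi t)\,d\nu(\xi)=\int\Delta_tG$. Its mass is tame. By the Cauchy--Schwarz inequality,
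\[
\E_{t,t'}\Big|\int\Delta_{t-t'}G\Big|^2=\iint\big|\E_te((\xi-\xi')t)\big|^2\,d\nu(\xi)\,d\nu(\xi')
\]
is large. Fixing $\xi'$, we obtain $|\theta_h|\le Z/2$ such that
\begin{equation}\label{E:freq}
\int\big|\E_{t\in I_{\lambda_1}}G_h(y+t)e(\theta_ht)\big|\,dy\quad\text{is large.}
\end{equation}
Summation by parts bounds the inner average by $K/|\theta_h|$, so $|\theta_h|$ is tame. Choose a $\lambda_1$-wave $\chi_h$ of frequency $\theta_h$ with $\int G_h\chi_h$ positive and large. For $h$ that is not good, put $\chi_h=0$ and $\theta_h=0$.

In $\E_h\int G_h\chi_h$, expand the displayed copy of $F$ as $\E_nF_n$, and apply \eqref{E:CS} for each $(y,n)$. This is the dual--difference interchange of \cite{PP}. It shows that
\[
\E_{h^0,h^1}\int\E_n\,\Delta_{h^0,h^1}F_n(y)\prod_\omega\CC^{r-|\omega|}\chi_{h^\omega}(y)\,dy
\]
is large. For each $(h^0,h^1)$ the integral is an instance of $\CS$, with $\alpha$ replaced by $0$ if $r\ge1$. Its functions with indices $j,\dots,\ell$ are $\lambda_1$-waves. By $(\mathrm I_{j-1})$, for a large proportion of pairs all the $h^\omega$ are good and
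\[
\Big|\sum_\omega(-1)^{|\omega|}\theta_{h^\omega}\Big|\le N^{-\kappa}.
\]

Fix $h^0$. For a large proportion of good $h$, we get $|\theta_h-\tilde\theta_h|\le N^{-\kappa}$. Here $\tilde\theta_h$ is a sum of functions, each independent of some coordinate of $h$, and $\tilde\theta_h=0$ if $r=0$. Put $\lambda_2=\min(\kappa,\lambda_1)/2$. In \eqref{E:freq} we may shorten $I_{\lambda_1}$ to $I_{\lambda_2}$ and then replace $\theta_h$ by $\tilde\theta_h$. So, for some $1$-bounded function $b$,
\[
\int\E_{h\in I_d^r}\E_{t\in I_{\lambda_2}}F(y+t+h_1+\dots+h_r)\prod_ib_i(y+t,h)\,e(\tilde\theta_ht)\,b(y,h)\,dy
\]
is large. Every factor other than $F$ is a product of functions independent of $t$ or of some $h_i$. Thus $F$ is biased along $r$ copies of $I_d$ and one copy of $I_{\lambda_2}$. This proves the claim.

\smallskip
\emph{Step 3.} By symmetry and the claim for $j=\ell$, any one function may be replaced by a $\lambda'$-wave of frequency zero. Do this for every function except $f_i$. Then $\int f_iF$ is large for a function $F$ with $\int|F(y+t)-F(y)|\,dy\le K|t|N^{-\lambda'}$. The theorem follows with $\kappa=\lambda'/2$.
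\end{proof}

\subsection{Almost everywhere convergence}

Let $\tilde X=X\times[0,1)$ carry the product measure and the suspension flow
\[
S^t(x,s)=(T^{\fl{s+t}}x,\ s+t-\fl{s+t}).
\]
We regard functions on $X$ as functions on $\tilde X$. For a sequence $w$, put
\[
B_N^w=\E_{n\in[N]}\,w(n)\prod_{i=1}^\ell f_i\circ S^{p_i(n)}.
\]

\begin{proposition}\label{P:cob}
Let the $f_i$ be $1$-bounded, with $f_j=g-Tg$ for some $j$ and some bounded $g$. Fix $C\ge1$ and put $R=\exp((\log\log N)^C)$. If $N$ is sufficiently large, then $\|B_N^w\|_{L^2(\tilde X)}\le1/R$ for every $w(n)=e(an/q)$ with $q\le R$.
\end{proposition}

\begin{proof}
Suppose not, and put $f_0=\overline{B^w_N}$. Along each orbit of the flow, $f_0,\dots,f_\ell$ have variation $O(1)$ on unit intervals. For $\omega\in\tilde X$ and $y\in\LL$, define the admissible functions
\[
f_{0,\omega}(y)=\one_{(0,H]}(y)f_0(S^y\omega),\qquad f_{i,\omega}(y)=\one_{[-C'H,C'H]}(y)f_i(S^{y+p_i(0)}\omega),
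\]
where $C'$ is a sufficiently big constant. By \eqref{E:round} and invariance of the measure,
\[
\|B_N^w\|_2^2=\int_{\tilde X}\CS(f_{0,\omega},\dots,f_{\ell,\omega})\,d\omega+O(1/N),
\]
with $\alpha=a/q$. So $\CS$ is large for some $\omega$. But telescoping gives $|\E_{t\in I_\kappa}f_{j,\omega}(y+t)|\ll N^{-\kappa}$ for every $y$. This contradicts Theorem~\ref{T:inv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
First let the $f_i$ be as in Proposition~\ref{P:cob}. For each $\vartheta>1$, the norms $\|B_N^1\|_2$ are summable along $N=\fl{\vartheta^k}$. So $B_N^1\to0$ almost everywhere along this sequence. The summands are bounded, so letting $\vartheta\to1$ gives convergence along all $N$. That is, for almost every $x$ and almost every $s\in[0,1)$,
\[
\E_{n\in[N]}\prod_if_i(T^{\fl{p_i(n)+s}}x)\to0.
\]
Each sequence $p_i(n)$ is equidistributed modulo $1$. Hence $\fl{p_i(n)+s}=\fl{p_i(n)}$ outside a set of density $s$. Letting $s\to0$ proves \eqref{E:main} in this case. By multilinearity, \eqref{E:main} holds whenever each $f_i$ is the sum of a bounded invariant function and the coboundary of a bounded function.

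We may assume that all $r_i$ are finite, and such sums are then dense in $L^{r_i}(\mu)$. Apply Theorem~\ref{T:max} on $\tilde X$, with $T_k$ the time of the flow given by the $k$-th coefficient of $p_i$. Since
\[
|f(T^{\fl t}x)|\le(|f|+|T^{-1}f|)(T^{\fl{t+s}}x)\qquad(0\le s<1),
\]
the operator $M_if=\sup_N\E_{n\in[N]}|T^{\fl{p_i(n)}}f|$ is bounded on $L^r(\mu)$ for $r>1$.

Put $\vartheta=\sum_i1/r_i<1$. By H\"older's inequality, the averages in \eqref{E:main} are dominated by
\[
\prod_iM_i(|f_i|^{\vartheta r_i})^{1/(\vartheta r_i)},
\]
whose $L^1$ norm is $\ll\prod_i\|f_i\|_{r_i}$. The theorem follows by approximation.
\end{proof}

\subsection{Convergence along primes}

\begin{proof}[Proof of Theorem~\ref{T:primes}]
For $1$-bounded $f_i$ and any sequence $w$ supported in $[N]$, we have
\begin{equation}\label{E:vN}
\|B_N^w\|_2\ll\|w\|_{U^s[N]},
\end{equation}
with $s$ depending only on $\ell$ and $d$; compare \cite[Lemma~3.5]{FHK}. Indeed, let $p_1$ have minimal degree. Expanding the square bounds $\|B_N^w\|_2^2$ by $N^{-1}\sum_{|h|<N}\|B_{N,h}\|_2$. Here $B_{N,h}$ has weight $\Delta_hw$, and its iterates are the nonconstant polynomials among $p_i(n+h)-p_1(n)$ and $p_i(n)-p_1(n)$. This family has smaller type for every $h$. Induction on the type and H\"older's inequality give \eqref{E:vN}.

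Now let the $f_i$ be as in Proposition~\ref{P:cob}. By \eqref{E:vN} and Theorem~\ref{T:Lambda}, we may replace $\Lambda$ by $\Lambda_z$ in $B_N^\Lambda$, where $z=\exp((\log\log N)^2)$. The error in $L^2$ is $O((\log N)^{-2})$.

Truncate the inclusion--exclusion formula for $\Lambda_z$ at $k=\lceil\log\log N\rceil$ prime factors. By the Bonferroni inequalities, the mean error on $[N]$ is
\[
\ll\frac{\log z}{(k+1)!}\Big(\sum_{p\le z}\frac1p\Big)^{k+1}\ll(\log N)^{-2}.
\]
What remains is a combination of phases $e(an/q)$ with $q\le z^k$, and the moduli of its coefficients have a tame sum. Proposition~\ref{P:cob} now gives $\|B_N^\Lambda\|_2\ll(\log N)^{-2}$.

As before, and by the prime number theorem, $B_N^\Lambda\to0$ almost everywhere. Hence the corresponding averages over primes tend to zero. Each $p_i$ is equidistributed modulo $1$ along the primes \cite{Rh}, and Theorem~\ref{T:max} holds along the primes. So the rest of the proof of Theorem~\ref{T:main} applies unchanged.
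\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D. Altman, M. Sawhney, \emph{On polynomial progressions via transference}, preprint (2025).

\bibitem{Be} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{BL} V. Bergelson, A. Leibman, \emph{Distribution of values of bounded generalized polynomials}, Acta Math. 198 (2007).

\bibitem{Bo1} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).

\bibitem{Bo2} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990).

\bibitem{CDKR} M. Christ, P. Durcik, V. Kova\v c, J. Roos, \emph{Pointwise convergence of certain continuous-time double ergodic averages}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{DKKST1} S. Donoso, A. Koutsogiannis, B. Kuca, W. Sun, K. Tsinas, \emph{Seminorm estimates and joint ergodicity for pairwise independent Hardy sequences}, arXiv:2410.15130.

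\bibitem{DKKST2} S. Donoso, A. Koutsogiannis, B. Kuca, W. Sun, K. Tsinas, \emph{Resolving the joint ergodicity problem for Hardy sequences}, arXiv:2506.20459.

\bibitem{FHK} N. Frantzikinakis, B. Host, B. Kra, \emph{The polynomial multidimensional Szemer\'edi theorem along shifted primes}, Israel J. Math. 194 (2013).

\bibitem{FK} N. Frantzikinakis, B. Kuca, \emph{Joint ergodicity for commuting transformations and applications to multiple recurrence}, Invent. Math. 239 (2025).

\bibitem{Fu} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977).

\bibitem{GTZ} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem{KK} D. Karageorgos, A. Koutsogiannis, \emph{Integer part independent polynomial averages and applications along primes}, arXiv:1708.06820.

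\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

\bibitem{KMT} B. Krause, M. Mirek, T. Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).

\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao, J. Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes}, arXiv:2409.10510.

\bibitem{KKL} N. Kravitz, B. Kuca, J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{Le} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah, M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{Ma} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, preprint (2021).

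\bibitem{MT} M. Mirek, B. Trojan, \emph{Discrete maximal functions in higher dimensions and applications to ergodic theory}, Amer. J. Math. 138 (2016).

\bibitem{MWW} M. Mirek, R. Wan, J. Wright, \emph{Pointwise convergence of polynomial multiple ergodic averages along the primes}, arXiv:2505.15549.

\bibitem{OA} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint (2026), github.com/openai/math.

\bibitem{Pe} S. Peluse, \emph{Bounds for sets without polynomial progressions}, Forum Math. Pi 8 (2020).

\bibitem{PP} S. Peluse, S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

\bibitem{Rh} G. Rhin, \emph{Sur la r\'epartition modulo 1 des suites $f(p)$}, Acta Arith. 23 (1973).

\bibitem{TT} T. Tao, J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

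\bibitem{Tr} B. Trojan, \emph{Variational estimates for discrete operators modeled on multi-dimensional polynomial subsets of primes}, Math. Ann. 374 (2019).

\bibitem{Wa} M. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).

\end{thebibliography}

\end{document}
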